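# Optimal benchmark tracking with several singular controls is a state reflection

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies benchmark tracking by a fund with several accounts, in which capital can be injected, withdrawn or transferred at proportional costs. With one account, the cheapest injection is a running maximum, and the problem becomes one of controlling a reflected state. Whether an optimal singular control remains a reflection when several directions interact is a long-standing question. We show that it does, in every dimension and for any finite set of directions, provided the tracking cost is strictly convex. An optimal control never jumps after time zero, even with degenerate noise or a benchmark containing a running maximum. Hard floors are allowed for transfer networks. When the noise is nondegenerate, the optimal state is the unique strong solution of a Skorokhod problem in the waiting region. The proof needs no regularity of the free boundary, at its corners or elsewhere.

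## 1 Introduction

Consumption and investment problems in the tradition of Merton (1971) are often combined with a requirement that wealth keep up with a benchmark. In the relaxed formulation of Bo, Liao and Yu (2021) and Bo, Huang and Yu (2025a), a manager with wealth $V$ meets the floor $V+A\ge M$ by injecting capital $A$ at a linear cost. Their analysis starts from the fact that the cheapest injection is $A_t=\sup_{s\le t}(M_s-V_s)^+$. This turns the singular control into the local time of a reflected state. Later work, such as Bo, Huang and Yu (2025b, 2026), starts in the same way.

That formula is one-dimensional. If several accounts are coupled through transfers or a joint tracking error, the manager must choose both when to act and in which direction. We show that the optimal action is still a reflection.

Let $W$ be a multidimensional Brownian motion on its canonical space, with the augmented natural filtration. The balances of $d$ accounts follow
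$$
X_t=x+\int_0^t b(\alpha_s)\,ds+\int_0^t\sigma(\alpha_s)\,dW_s+RL_t. \tag{1.1}
$$
The progressively measurable control $\alpha$ represents portfolio and consumption. The singular control $L$ is adapted, right-continuous, nondecreasing and $\mathbb R^m_+$-valued, with $L_{0-}=0$. The columns $r_1,\dots,r_m$ of $R$ are the available interventions. For example, $e_i$ is an injection, $-e_i$ a withdrawal and $e_i-e_k$ a transfer.

The benchmark is $M_t=\Lambda Z_t$, where $\Lambda$ is a matrix and $Z$ is a Markov factor started from $z$. The value function is
$$
v(x,z)=\inf_{(\alpha,L)}\mathbb E\left[\int_0^\infty e^{-\rho t}\big(f(X_t-M_t)+g(\alpha_t)\big)dt+\int_{[0,\infty)}e^{-\rho t}\beta\cdot dL_t\right], \tag{1.2}
$$
with or without the floors $X_t\ge M_t$. Here $f$ is the tracking cost, and $-g$ is, up to a constant, the utility of consumption. The *waiting region* is
$$
\mathcal C=\{S_j>0\text{ for all }j\},\qquad S_j:=\beta_j+r_j\cdot D_xv .
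$$
We address two questions.

1. Can an optimal $L$ jump after time zero?
2. Is the optimal state a diffusion reflected at $\partial\mathcal C$, and does this property identify it?

In one dimension the answers are classical; see Beneš, Shepp and Witsenhausen (1980) and Karatzas (1983). In higher dimensions, optimal controls exist by Menaldi and Taksar (1989) and Budhiraja and Ross (2006). Reflecting optimal controls were obtained by Soner and Shreve (1989) in the plane with Euclidean cost, and by Chiarolla and Haussmann (1994) for a planar monotone follower. Soner and Shreve (1991) and Dianetti and Ferrari (2023) treat one controlled coordinate in any dimension. The latter paper also allows state-dependent coefficients.

For several directions in general dimension, the closest results are those of Kruk (2000) and Boryc and Kruk (2016). They characterize the optimal control by a modified Skorokhod problem in which jumps are permitted. The usual way to exclude jumps is to prove that $\partial\mathcal C$ is regular and then construct a reflected process, for instance by Dupuis and Ishii (1993). With finitely many directions, this approach meets corners at which several $S_j$ vanish. Williams, Chow and Menaldi (1994) study the free boundary away from corners, and the recent regularity analysis of Chen and Qian (2026) also distinguishes corner points from the rest. To our knowledge, both questions have remained open for general polyhedral costs.

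Theorem 3.1 answers the first question negatively, and Theorem 4.1 answers the second affirmatively. The idea is as follows. Suppose a jump is imminent. By strict convexity, it would have been cheaper to make half of it slightly earlier. The only reason to wait is therefore the chance that the jump will be called off. We prove that this chance is bounded below, however close the jump is. In a Brownian filtration, that is impossible.

The preparatory facts in Section 2 follow standard lines, and the second-difference estimate goes back to the papers of Menaldi and Taksar and of Soner and Shreve. The main argument, in Section 3, appears to be new.

The results have some limits. We assume a compact set of regular controls and a strictly convex $f$. The one-account model of Bo, Huang and Yu (2025a), in which reflection is explicit, is therefore not a special case. Their running-maximum benchmark is covered when the floor is replaced by a penalty, while hard floors are covered for benchmarks such as geometric Brownian motion. The coefficients in (1.1) do not depend on $X$, which excludes the model of Davis and Norman (1990). We make no claim about the smoothness of $\partial\mathcal C$.

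Section 2 states the assumptions and the basic properties of $v$. Section 3 proves continuity of optimal controls, and Section 4 gives the verification theorem. The lemmas of Section 2 are proved in Appendix A.

## 2 Formulation and Properties of the Value Function

Vector inequalities are componentwise, and $C,c$ denote positive constants that may change from line to line. For a process $Y$, put $\|Y\|_q^q=\mathbb E\int_0^\infty e^{-\rho t}|Y_t|^q dt$. The following assumptions hold throughout.

**(A)** The control $\alpha$ takes values in a compact convex subset $\mathbb A$ of a Euclidean space. The maps $b,\sigma$ are affine, and $g\ge0$ is continuous and convex. The function $f\ge0$ is strictly convex with a Lipschitz gradient. The constants $\rho,\beta_1,\dots,\beta_m$ are positive.

**(Z)** The processes $Z^z$, $z\in\mathcal Z$, are continuous, adapted and jointly measurable. They take values in an open convex set $\mathcal Z\subset\mathbb R^N$, where $N=0$ is allowed. They form a flow: after time $s$, $Z^z$ is the process started from $Z^z_s$ and driven by $W_{s+\cdot}-W_s$. Locally uniformly in $z$, and for small $h$,
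$$
\Big\|\sup_{s\le\cdot}|Z^z_s|\Big\|_2\le C,\qquad \|Z^{z+h}-Z^z\|_2\le C|h|,\qquad \|Z^{z+h}+Z^{z-h}-2Z^z\|_q\le C|h|^2. \tag{2.1}
$$
Here either $q=2$, or $q=1$ and $f$ is Lipschitz. If $\nu\le1$ is a stopping time up to which $Z$ stays in a compact set $K\subset\mathcal Z$, then
$$
\mathbb E\sup_{t\le\nu}|Z_t-Z_0|^2\le C_K\,\mathbb E\nu . \tag{2.2}
$$

For large $\rho$, (Z) holds for any diffusion, possibly degenerate, whose coefficients have bounded first and second derivatives.

It also holds, with $q=1$, for the benchmark $G+\bar B$ of Bo, Huang and Yu (2025a). Here $G$ is a geometric Brownian motion with parameters $\mu_Z,\sigma_Z$ satisfying $2\mu_Z+\sigma_Z^2<\rho$. The process $B$ is a nondegenerate Brownian motion with drift, and $\bar B_t=\bar b\vee\sup_{s\le t}B_s$. Take $Z=(G,B,\bar B)$. The second difference of $\bar B_t$ is at most $C|h|$ and vanishes unless $|\bar b-\sup_{s\le t}B_s|\le2|h|$. The density of this supremum is at most $C(1+t^{-1/2})$, which gives (2.1). In this example $Z^z_0\ne z$ when $\bar b<B_0$. Such values of $z$ are used only to establish the regularity of $v$; elsewhere $Z_0^z=z$.

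Some statements need nondegeneracy.

**(E)** $Z$ is an Itô diffusion with locally Lipschitz coefficients, and the diffusion matrix of $(X,Z)$ is positive definite for every $(\alpha,z)\in\mathbb A\times\mathcal Z$.

We treat two cases.

* **Case I (no hard floor).** The matrix $R$ is arbitrary, and every control is admissible.
* **Case II (hard floors).** A control is admissible if $X_t\ge M_t$ for all $t\ge0$. Each $r_j$ is an injection, a withdrawal or a transfer, and all $d$ injections are available. The factor solves a linear SDE, and (E) holds.

In both cases $v$ is defined on all of $\mathbb R^d\times\mathcal Z$, because $L$ may jump at time zero.

Integration by parts writes the cost in (1.2) as $\mathbb E\int_0^\infty e^{-\rho t}F_t\,dt$, where
$$
F_t=f(X_t-M_t)+g(\alpha_t)+\rho\beta\cdot L_t .
$$
We also set
$$
N_t=\int_0^te^{-\rho s}F_s\,ds+e^{-\rho t}\big(v(X_t,Z_t)+\beta\cdot L_t\big),\qquad U_t=X_t-RL_t .
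$$
The process $U$ is continuous and has bounded drift and volatility.

**Lemma 2.1.** *The function $v$ is finite, continuous and convex in $x$. In Case II it is jointly convex. An optimal control exists, and all optimal controls have the same state $X$.*

*For every admissible control and bounded stopping time $\nu$, we have $\mathbb EN_\nu\ge v(x,z)$. For an optimal control, $N$ is a continuous martingale with $N_0=v(x,z)$. Moreover, given $\mathcal F_s$, the control $(\alpha_{s+\cdot},L_{s+\cdot}-L_s)$ is almost surely optimal from $(X_s,Z_s)$.*

For $\ell\in\mathbb R^m_+$, the loss from making the intervention $\ell$ at once is
$$
\Pi_\ell(x,z):=v(x+R\ell,z)+\beta\cdot\ell-v(x,z)\ge0. \tag{2.3}
$$

**Lemma 2.2.** *The gradient of $v$ is locally Lipschitz on $\mathbb R^d\times\mathcal Z$.*

In particular, each $S_j$ is continuous and nonnegative. A nonnegative $C^{1,1}$ function satisfies $|D\Pi|^2\le C\Pi$ locally. Hence, for $\xi,\xi'$ in a compact convex set,
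$$
\Pi_\ell(\xi')\le C\big(\Pi_\ell(\xi)+|\xi'-\xi|^2\big). \tag{2.4}
$$

**Lemma 2.3.** *For an optimal control, almost surely, $\Pi_{\Delta L_t}(X_{t-},Z_t)=0$ for all $t\ge0$, and*
$$
\int_{[0,\infty)}S_j(X_t,Z_t)\,dL^j_t=0,\qquad j=1,\dots,m .
$$

## 3 Continuity of the Optimal Singular Control

Our main theorem is the following.

**Theorem 3.1.** *In Case I and in Case II, for every initial state and every optimal control $(\alpha,L)$, the process $L$ almost surely has no jump in $(0,\infty)$.*

We first show that half of any optimal jump strictly lowers the running cost. Let $\mathcal T$ be the set of triples $(\bar x,\bar z,\ell)$, with $\ell\in\mathbb R^m_+\setminus\{0\}$, such that
$$
f(\bar x+R\ell-\Lambda\bar z)+\rho\beta\cdot\ell<f(\bar x-\Lambda\bar z) \tag{3.1}
$$
and, in Case II,
$$
(\bar x+R\ell-\Lambda\bar z)_i>0\quad\text{whenever }(R\ell)_i<0. \tag{3.2}
$$

**Lemma 3.2.** *For an optimal control, almost surely, $(X_{t-},Z_t,\frac12\Delta L_t)\in\mathcal T$ at every jump time $t>0$.*

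*Proof.* Countably many stopping times exhaust the jumps of $L$. Let $\tau>0$ be one of them, put $\Delta=\Delta L_\tau$, and define
$$
\phi(s)=f(X_{\tau-}+sR\Delta-M_\tau)+s\rho\beta\cdot\Delta .
$$
On the event $\{\phi(\frac12)<\phi(1)\}$, replace $L$ by $L-\frac12\Delta\mathbf 1_{[\tau,\tau')}$. This process is still nondecreasing. By right-continuity, the stopping time $\tau'>\tau$ can be chosen so that $F$ is strictly lower on $[\tau,\tau')$.

In Case II we can also keep the floors. If $(R\Delta)_i\le0$, account $i$ is not reduced. If $(R\Delta)_i>0$, its modified balance at $\tau$ exceeds the floor by at least $\frac12(R\Delta)_i$, and so stays above it for a while.

Optimality therefore gives $\phi(\frac12)\ge\phi(1)$. Since $\beta\cdot\Delta>0$, this forces $R\Delta\ne0$. Then $\phi$ is strictly convex, so $\phi(0)>\phi(\frac12)$, which is (3.1). Condition (3.2) follows from $X_\tau\ge M_\tau$. ∎

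Now fix $(\bar x,\bar z)$ and $\ell\in\mathbb R_+^m\setminus\{0\}$. Let $O_\delta$ be the open ball of radius $\delta<|\ell|$ about $(\bar x,\bar z)$. For an optimal control started from $(x,z)\in O_\delta$, set
$$
\theta=1\wedge\inf\{t\ge0:\ (X_t,Z_t)\notin O_\delta\ \text{ or }\ |L_t|\ge\delta\},\qquad Q_t=\sup_{s\le t}\big(|U_s-x|^2+|Z_s-z|^2\big).
$$
Constants below may depend on $(\bar x,\bar z,\ell,\delta)$. They do not depend on the initial state or on the optimal control.

The next lemma says that the manager cannot wait long when acting now costs little.

**Lemma 3.3.** *For all sufficiently small $\delta$,*
$$
\mathbb E\theta\le C\,\Pi_\ell(x,z).
$$
*In particular, $\Pi_\ell(x,z)>0$ if some optimal control from $(x,z)$ has $L_0=0$.*

*Proof.* Write $\Pi=\Pi_\ell(x,z)$. Let $(\alpha',L')$ be the control that makes the intervention $\ell$ at time zero and then acts optimally. Its cost is $v(x,z)+\Pi$, and $L'\ge\ell$. Denote its state by $X'$, and put $U'=X'-RL'$. Define
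$$
\zeta=\inf\{t:|X'_t-X_t|\le\delta\},\qquad \zeta'=\inf\{t:|U'_t-x|\ge\delta\},\qquad \nu=\theta\wedge\zeta\wedge\zeta' .
$$

For a strictly convex $f$, the gap $\frac12f(y)+\frac12f(y+se)-f(y+\frac s2e)$ is continuous, positive and nondecreasing in $s>0$. It is therefore at least some $c>0$ when $y$ lies in a compact set, $|e|=1$ and $s\ge\delta$. The average of the two controls is admissible, so
$$
v(x,z)\le v(x,z)+\tfrac12\Pi-c\,e^{-\rho}\,\mathbb E\nu .
$$
Thus $\mathbb E\nu\le C\Pi$. Since $\theta\le1$, it remains to show that $\mathbb P(\nu<\theta)\le C\Pi$.

First,
$$
\mathbb P(\nu=\zeta')\le\delta^{-2}\,\mathbb E|U'_\nu-x|^2\le C\,\mathbb E\nu .
$$

Next, consider
$$
D=v(X'_\nu,Z_\nu)+\beta\cdot L'_\nu-v(U'_\nu,Z_\nu),
$$
which is nonnegative by (2.3). Lemma 2.1 and $F\ge0$ give
$$
\mathbb E\,e^{-\rho\nu}\big(v(X'_\nu,Z_\nu)+\beta\cdot L'_\nu\big)\le v(x,z)+\Pi .
$$
We also have
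$$
\mathbb E\,e^{-\rho\nu}v(U'_\nu,Z_\nu)\ge v(x,z)-C\,\mathbb E\nu .
$$
In Case I, this is Lemma 2.1 for the control $(\alpha',0)$, whose running cost is bounded before $\nu$. In Case II, it follows from the convexity of $v$, because $(U',Z)$ is bounded and has bounded drift before $\nu$. Subtracting gives $\mathbb ED\le C\Pi$.

On $\{\nu=\zeta<\theta\}$ we have $|X'_\nu-U'_\nu|\le4\delta$. Since $v$ is locally Lipschitz, $D\ge\frac12\beta\cdot\ell$ on this event when $\delta$ is small. Hence $\mathbb P(\nu=\zeta<\theta)\le C\Pi$, and the estimate follows.

For the last assertion, note that $L_0=0$ implies $\theta>0$. ∎

We shall compare the optimal control with one that makes the intervention $\ell$ at once and afterwards does only what the floors require. That later activity must be of the size of the noise, and must never exceed $L$.

**Lemma 3.4.** *Let $\delta$ be small and $L_0=0$. There is a continuous, nondecreasing, adapted process $\lambda$ on $[0,\theta]$, with $\lambda_0=0$, such that*
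$$
\lambda_t\le L_t\quad(t<\theta),\qquad |\lambda_t|\le C\sqrt{Q_t},
$$
*and, in Case II, $U_t+R\lambda_t\ge M_t$.*

*Proof.* In Case I take $\lambda=0$.

In Case II, call $j$ *active* if $S_j(\bar x,\bar z)=0$. For small $\delta$, Lemma 2.3 shows that only active components of $L$ increase before $\theta$. The active transfers contain no directed cycle. Indeed, around a cycle the $r_j$ sum to zero, so the $S_j$ sum to $\sum\beta_j>0$. We may thus number the accounts so that every active transfer goes from a higher number to a lower one.

Put $\lambda^j=0$ for withdrawals and for inactive $j$. Suppose $\lambda^j$ has been defined for all interventions that pay into accounts $1,\dots,i-1$. Then the cumulative outflow $o_t$ from account $i$ under $\lambda$ is known. Set
$$
n_t=\sup_{s\le t}\,(M^i_s-U^i_s+o_s)^+ .
$$
Let $I_t$ be the cumulative inflow to account $i$ under $L$. We have $X^i\ge M^i$, and $o$ is at most the outflow under $L$. Since $I$ is nondecreasing, $n_t\le I_t$ for $t<\theta$.

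Consider the first $n_t$ units that account $i$ has received under $L$, with simultaneous receipts split proportionally. For each $j$ that pays into $i$, let $\lambda^j_t$ be the number of these units that came through $j$. These processes are continuous, nondecreasing and adapted. They satisfy $\lambda^j_t\le L^j_t$ and sum to $n_t$, so the $i$-th floor holds.

Finally, $x\ge M_0$ gives $n_t\le C\sqrt{Q_t}+o_t$. The bound on $\lambda$ follows by induction on $i$, and we extend $\lambda$ to $\theta$ by continuity. ∎

The central estimate shows that a jump is never nearly certain.

**Proposition 3.5.** *Let $(\bar x,\bar z,\ell)\in\mathcal T$. There are $\delta,\eta>0$ such that every optimal control started in $O_\delta$ with $L_0=0$ satisfies*
$$
\mathbb P(\Delta L_\theta\ge\ell)\le1-\eta .
$$

*Proof.* Put $\varepsilon^2=\Pi_\ell(x,z)$, which is positive by Lemma 3.3. That lemma, (2.2) and Doob's inequality give
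$$
\mathbb EQ_\theta\le C\,\mathbb E\theta\le C_1\varepsilon^2. \tag{3.3}
$$

On $[0,\theta]$, consider the control $(\alpha,\tilde L)$ with $\tilde L=\ell+\lambda$. Its state is $\tilde X=U+R\ell+R\lambda$. Before $\theta$, the processes $X$ and $\tilde X$ are within $O(\delta)$ of $\bar x$ and $\bar x+R\ell$, respectively, and $|\lambda|\le|L|<\delta$. For small $\delta$, (3.1) therefore gives $\tilde F\le F$ on $[0,\theta)$.

In Case II this control respects the floors. For accounts with $(R\ell)_i\ge0$, this follows from Lemma 3.4. For the others, it follows from (3.2). After $\theta$, we continue it in any admissible way.

Define
$$
G_t=e^{-\rho t}\Big(v(\tilde X_t,Z_t)+\beta\cdot\tilde L_t-v(X_t,Z_t)-\beta\cdot L_t\Big),\qquad t\le\theta .
$$
We need three properties of $G$.

First, apply Lemma 2.1 to $(\alpha,\lambda)$ started from $(x+R\ell,z)$, and to the optimal control started from $(x,z)$. Since $\tilde F\le F$, we obtain
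$$
\mathbb EG_\nu\ge\varepsilon^2\quad\text{for every stopping time }\nu\le\theta. \tag{3.4}
$$

Second, since $L_t\ge\lambda_t$, inequality (2.3) gives
$$
v(X_t,Z_t)+\beta\cdot L_t\ge v(U_t+R\lambda_t,Z_t)+\beta\cdot\lambda_t .
$$
Together with (2.4) and Lemma 3.4, this yields
$$
G_t\le\Pi_\ell(U_t+R\lambda_t,Z_t)\le C_2(\varepsilon^2+Q_t),\qquad t\le\theta. \tag{3.5}
$$

Third, on the event $E=\{\Delta L_\theta\ge\ell\}$ we have $L_\theta\ge\ell+L_{\theta-}\ge\tilde L_\theta$. By (2.3) again,
$$
G_\theta\le0\quad\text{on }E. \tag{3.6}
$$

For $K\ge1$, take $\nu=\theta\wedge\inf\{t:Q_t=K\varepsilon^2\}$. Since $Q$ is continuous, $G_\nu\le2C_2K\varepsilon^2$. On $E\cap\{Q_\theta<K\varepsilon^2\}$ we have $\nu=\theta$, and hence $G_\nu\le0$. Thus (3.4) gives
$$
1\le2C_2K\Big(\mathbb P(E^c)+\mathbb P(Q_\theta\ge K\varepsilon^2)\Big). \tag{3.7}
$$

Let $K_0=\exp(4C_1C_2)$. By (3.3),
$$
\int_1^{K_0}\mathbb P(Q_\theta\ge K\varepsilon^2)\,dK\le C_1 .
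$$
So some $K\in[1,K_0]$ satisfies
$$
K\,\mathbb P(Q_\theta\ge K\varepsilon^2)\le\frac{C_1}{\log K_0}=\frac1{4C_2}.
$$
For this $K$, (3.7) yields $\mathbb P(E^c)\ge1/(4C_2K_0)=:\eta$. ∎

*Proof of Theorem 3.1.* Fix $(\bar x,\bar z,\ell)\in\mathcal T$, and take $\delta,\eta$ from Proposition 3.5. For rational $s\ge0$, let
$$
\theta_s=(s+1)\wedge\inf\{t\ge s:\ (X_t,Z_t)\notin O_\delta\ \text{ or }\ |L_t-L_s|\ge\delta\}.
$$
The control shifted to time $s$ is conditionally optimal and has no initial jump. Therefore
$$
\mathbb P(\Delta L_{\theta_s}\ge\ell\mid\mathcal F_s)\le1-\eta\quad\text{on }\{(X_s,Z_s)\in O_\delta\}. \tag{3.8}
$$

Fix a rational $s_0$, and put $\tau=\theta_{s_0}$ and $E=\{\tau>s_0,\ \Delta L_\tau\ge\ell\}$. On $E\cap\{s_0\le s<\tau\}$ we have $\theta_s=\tau$, because $|\ell|>\delta$. Hence (3.8) gives
$$
\mathbb P(E\mid\mathcal F_s)\le1-\eta\quad\text{on }\{s_0\le s<\tau\}.
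$$
The martingale $\mathbb P(E\mid\mathcal F_t)$ is continuous, since the filtration is Brownian. It equals $\mathbf 1_E$ at $\tau$. Letting $s\uparrow\tau$ along the rationals shows that $\mathbb P(E)=0$.

Any jump at a time $t>0$ with $(X_{t-},Z_t)\in O_\delta$ and $\Delta L_t\ge\ell$ realizes $E$ for some rational $s_0<t$. So, almost surely, there is no such jump. In particular, $(X_{t-},Z_t,\frac12\Delta L_t)$ never belongs to
$$
O_\delta\times\{\ell':\ 2\ell'_j>\ell_j\text{ for all }j\text{ with }\ell_j>0\}.
$$
This set is an open neighbourhood of $(\bar x,\bar z,\ell)$, and countably many such neighbourhoods cover $\mathcal T$. Lemma 3.2 now excludes every jump at a positive time. ∎

**Remark 3.6.** Continuity of the benchmark is not enough, so a condition such as (2.1) is needed. Take $X=-3+L$, $f(y)=y^2/2$, $g=0$, $\rho=\frac12$ and $\beta=2$. Let $M$ be $W-1$ stopped at its first zero $T$. Consider
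$$
X_t=\sup_{s\le t}M_s-2\quad(t<T),\qquad X_t=-1\quad(t\ge T).
$$
The marginal running cost is $D=X-M+1$. Before $T$ it is a Brownian motion reflected at $-1$, and afterwards it is zero. Itô's formula gives
$$
\mathbb E\left[\int_t^\infty e^{-(s-t)/2}D_s\,ds\,\Big|\,\mathcal F_t\right]=2\big(D_t+e^{-D_t-1}\big)\mathbf 1_{\{t<T\}} .
$$
This process is nonnegative and vanishes whenever $L$ increases. By convexity, these first-order conditions imply optimality, as in Bank and Riedel (2001). Yet $L$ jumps by $1$ at $T$, although $M$ is a continuous martingale with bounded volatility.

## 4 Verification Theorem

In this section we assume (E). Let $\mathcal L^a$ be the generator of $(X,Z)$ when $\alpha\equiv a$ and $L\equiv0$. By Lemma 2.2, the function
$$
H(x,z,a)=\mathcal L^av(x,z)-\rho v(x,z)+f(x-\Lambda z)+g(a)
$$
is defined for almost every $(x,z)$. We fix a Borel version.

We use the following consequence of the estimates of Krylov (1987). *A continuous semimartingale whose quadratic covariation has a locally bounded and locally uniformly positive definite density spends zero time, almost surely, in any given Lebesgue-null set.* Its finite-variation part may be singular.

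**Theorem 4.1.** *Assume (E), in Case I or Case II. An admissible control $(\alpha,L)$ is optimal if and only if the following hold almost surely.*

* *(i) $\Pi_{L_0}(x,z)=0$, and $L$ has no jump after time zero.*
* *(ii) $(X_t,Z_t)\in\mathcal C$ for almost every $t$, and hence $(X_t,Z_t)\in\overline{\mathcal C}$ for every $t\ge0$.*
* *(iii) After time zero, $L^j$ increases only when $(X_t,Z_t)\in\partial\mathcal C\cap\{S_j=0\}$.*
* *(iv) $\alpha_t$ minimizes $H(X_t,Z_t,\cdot)$ for almost every $t$.*

*Consequently, the system (1.1) with (i)–(iv) has a strong solution, and any two strong solutions have the same state $X$.*

Conditions (i)–(iii) form the Skorokhod problem in the waiting region, with instantaneous reflection along $r_j$ on the face $\{S_j=0\}$.

*Proof.* Let the control be optimal. Then (i) follows from Lemma 2.3 and Theorem 3.1.

To prove (ii), fix $j$. By convexity and (2.3), $S_j$ is nonnegative and nondecreasing along $r_j$. Consider the Borel set
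$$
\Sigma_j=\{(x,z):\ S_j(x,z)=0,\ \ S_j(x+sr_j,z)>0\text{ for all }s>0\}.
$$
It meets each line parallel to $(r_j,0)$ in at most one point, so it is Lebesgue-null.

Fix $t$. The control shifted to time $t$ is almost surely optimal and has no initial jump. Lemma 3.3, centred at the current state, gives $\Pi_{se_j}(X_t,Z_t)>0$ for all $s>0$. Thus $S_j(X_t,Z_t)=0$ implies $(X_t,Z_t)\in\Sigma_j$. By Theorem 3.1 the state is a continuous semimartingale, so it spends no time in $\Sigma_j$. This proves (ii). Combining (ii) with Lemma 2.3 gives (iii).

Next, we identify the equation in $\mathcal C$. In Case II, a state below a floor requires an initial jump, so some $S_j$ vanishes there by Lemma 2.3. The open set $\mathcal C$ therefore lies strictly above the floors. In both cases, an optimal control started in $\mathcal C$ keeps $L=0$ until the state leaves $\mathcal C$.

By Lemma 2.1, $v$ thus satisfies in $\mathcal C$ the dynamic programming principle for the regular control alone. It follows that $v$ is a viscosity solution of $\min_aH=0$ there (Fleming and Soner, 2006, Chapter V). Since $v\in C^{1,1}_{\rm loc}$,
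$$
\min_{a\in\mathbb A}H(x,z,a)=0\quad\text{for almost every }(x,z)\in\mathcal C. \tag{4.1}
$$

Now take any admissible control satisfying (i), and apply Itô's formula to mollifications of $v$. Their gradients converge locally uniformly. Their Hessians converge almost everywhere and are locally bounded. Since the state avoids null sets, we obtain
$$
N_t=v(x,z)+\int_0^te^{-\rho s}H(X_s,Z_s,\alpha_s)\,ds+\sum_j\int_{(0,t]}e^{-\rho s}S_j(X_s,Z_s)\,dL^j_s+\text{a local martingale}. \tag{4.2}
$$

For an optimal control, $N$ is a martingale and the sum over $j$ vanishes. Hence $H(X_s,Z_s,\alpha_s)=0$ for almost every $s$. With (ii) and (4.1), this gives (iv).

Conversely, under (i)–(iv), both finite-variation terms in (4.2) vanish. Then $N$ is a nonnegative local martingale, so $\mathbb EN_t\le v(x,z)$. Since $v\ge0$, letting $t\to\infty$ shows that the cost is at most $v(x,z)$.

Existence and uniqueness now follow from Lemma 2.1. ∎

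**Remark 4.2.** If $\mathbb A$ is a single point, condition (iv) is void. Theorem 4.1 then says that the Skorokhod problem in the waiting region is strongly well posed and that its solution is optimal. This includes, in every dimension, the classical problem of following a nondegenerate Brownian motion by a process of bounded variation, at cost $\sum_i(\beta_i^+dL^{i,+}+\beta_i^-dL^{i,-})$ and with an arbitrary correlation matrix. It also includes the multidimensional monotone follower problem.

## Appendix A

*Proof of Lemma 2.1.* Take $\alpha$ constant. Take $L=0$ in Case I, and the minimal injections in Case II. Since $f$ grows at most quadratically, (2.1) shows that $v$ is locally bounded. Averaging controls proves the convexity statements, because $Z^z$ is affine in $z$ in Case II.

Let $(\alpha^n,L^n)$ be a minimizing sequence. Since all $\beta_j>0$, it is bounded in $L^1(e^{-\rho t}dt\otimes d\mathbb P)$. By the theorem of Komlós (1967), forward convex combinations converge almost everywhere to a pair $(\alpha,L)$. The limit $L$ has a nondecreasing, right-continuous, adapted version. Along a subsequence the states converge almost everywhere, and the floors persist by right-continuity. Convexity and Fatou's lemma show that $(\alpha,L)$ is optimal. If two optimal controls had different states, their average would be strictly cheaper.

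Continuity of $v$ follows from convexity in Case II. In Case I it follows from (A.1) below, whose proof uses only the existence of optimal controls.

The remaining assertions are the dynamic programming principle. By the flow property, the conditional expected cost after a stopping time $\nu$ is at least $e^{-\rho\nu}(v(X_\nu,Z_\nu)+\beta\cdot L_\nu)$.

This bound can be approached by pasting together countably many controls, because a control that is optimal from $(x,z)$ is nearly optimal from nearby states $(x',z')$. In Case I, this follows from (2.1). In Case II, we first add to each account the injection
$$
|x'-x|+\sup_{s\le t}|M_s^{z'}-M^z_s|,
$$
whose cost tends to zero as $(x',z')\to(x,z)$.

Hence $\mathbb EN_\nu\ge v(x,z)$. For an optimal control, the lower bound must be attained almost surely. This gives conditional optimality, and it also gives
$$
N_t=\mathbb E\Big[\int_0^\infty e^{-\rho s}F_s\,ds\,\Big|\,\mathcal F_t\Big].
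$$
This Brownian martingale is continuous. ∎

*Proof of Lemma 2.2.* **Case I.** We show that, locally uniformly in $\xi=(x,z)$ and for small $h=(h_x,h_z)$,
$$
|v(\xi+h)+v(\xi-h)-2v(\xi)|\le C|h|^2. \tag{A.1}
$$
Put $\Delta^2M=M^{z+h_z}+M^{z-h_z}-2M^z$. Since $f\ge0$ has a Lipschitz gradient, $|Df|^2\le Cf$. Thus $\|Df(X-M)\|_2\le C$ for controls of bounded cost. If $q=1$, then $Df$ is bounded.

Use an optimal control for $\xi$ at the points $\xi\pm h$. The second difference of the running cost is at most
$$
|Df(X-M)|\,|\Delta^2M|+C\Big(|h|^2+\sum_\pm|M^{z\pm h_z}-M^z|^2\Big).
$$
Hölder's inequality and (2.1) give the upper bound in (A.1).

For the lower bound, use at $\xi$ the average of optimal controls for $\xi\pm h$. Its tracking error is $Y+\frac12\Delta^2M$, where $Y$ is the average of their tracking errors. By convexity, $f(Y)$ is at most the average of their tracking costs. The difference $f(Y+\frac12\Delta^2M)-f(Y)$ is at most $|Df(Y)||\Delta^2M|+C|\Delta^2M|^2$. If $f$ is Lipschitz, it is at most $C|\Delta^2M|$. Applying (2.1) again proves (A.1).

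A locally bounded function satisfying (A.1) is locally semiconvex and semiconcave, hence $C^{1,1}_{\rm loc}$.

**Case II.** Let $p$ be a subgradient of $v$ at $\xi$, and put
$$
w(y)=v(\xi+y)-v(\xi)-p\cdot y\ge0 .
$$
It suffices to prove $w(y)\le C|y|^2$ for small $y$, locally uniformly in $\xi$.

Take an optimal control from $\xi$, and set $\Xi=(U,Z)$. Let $\nu$ be the minimum of a small time $t$ and the exit time of $Z$ from a fixed small ball about $z$. By (2.3) and Lemma 2.1, $\mathbb E\,e^{-\rho\nu}v(\Xi_\nu)\le v(\xi)$. Since $v\ge0$ and $\Xi$ has bounded drift before $\nu$,
$$
\mathbb E\,w(\Xi_\nu-\xi)\le Ct .
$$

For any unit vector $e$, the martingale part of $e\cdot(\Xi_\nu-\xi)$ has mean zero and fourth moment at most $Ct^2$. By (E), its variance is at least $ct$. The Paley–Zygmund inequality, applied to its positive part, gives for small $t$
$$
\mathbb P\big(e\cdot(\Xi_\nu-\xi)\ge c\sqrt t\big)\ge c .
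$$

The convex function $w$ attains its maximum $\bar w$ over $\{|y|\le c\sqrt t\}$ at some point $c\sqrt t\,e$. Every subgradient there is a nonnegative multiple of $e$. Hence $w\ge\bar w$ on the half-space $\{e\cdot y\ge c\sqrt t\}$. The last two displays yield $\bar w\le Ct$, as required. ∎

*Proof of Lemma 2.3.* The jump of $N$ at $t$ is $e^{-\rho t}\Pi_{\Delta L_t}(X_{t-},Z_t)$, where $N_{0-}=v(x,z)$. It vanishes by Lemma 2.1. The nondecreasing function $\ell\mapsto\Pi_\ell(X_{t-},Z_t)$ is then zero on $\{0\le\ell\le\Delta L_t\}$. Therefore $S_j(X_t,Z_t)=0$ whenever $\Delta L^j_t>0$.

For the continuous part, let $O$ be an open ball such that $S_j\ge\kappa>0$ on a neighbourhood of $\overline O$. In Case II, suppose for now that this neighbourhood lies strictly above the floors. Fix a rational $s$ and a small $h>0$. Let $\nu\le s+h$ be the first time from $s$ onward at which the state is outside $O$ or $L^j-L^j_s\ge h$.

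Omit the increase of $L^j$ on $(s,\nu)$, and call its total $D$. Omit also any jump of $L$ at $\nu$ when $\nu>s$. For small $h$, the new control is admissible up to $\nu$. Its running cost increases by at most $CD$ on $(s,\nu)$. At time $\nu$, the sum $v+\beta\cdot L$ decreases by at least $\kappa D$. Thus $N_\nu$ changes by at most $e^{-\rho\nu}(Ch-\kappa)D$.

Lemma 2.1 forces $D=0$ when $Ch<\kappa$. Every continuity time $t>0$ of $L$ at which the state lies in $O$ belongs to one of these intervals $(s,\nu)$. Taking countably many balls proves the claim in Case I, and away from the floors in Case II.

At the floors we use the convexity of $v$. By mollification and Itô's formula, the process
$$
v(X_t,Z_t)-\int_0^tDv(X_{s-},Z_s)\cdot d(X_s,Z_s)
$$
is nondecreasing. Since $N$ is a martingale, the measure $\sum_jS_j\,dL^j$ is then dominated by a locally bounded multiple of $dt$. By (E) and the occupation times formula, the times at which $X^i_t=M^i_t$ form a Lebesgue-null set. They therefore carry no mass. ∎
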